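\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\QLE}{\mathrm{QLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}

\title{Uniqueness of the quantum Loewner evolution $\QLE(8/3,0)$}
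\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantum Loewner evolution (QLE) is a growth process on a Liouville quantum gravity surface. Miller and Sheffield defined it as a subsequential limit of reshuffled SLE curves run in capacity time, and asked whether the limit is unique and whether the surface determines it. We answer both questions affirmatively for $\QLE(8/3,0)$, the continuum Eden model. The approximations converge in probability, and the limit is growth at unit speed in the $\sqrt{8/3}$-LQG metric. A step of independent interest is that the filled metric balls of the Brownian sphere solve a Loewner equation driven by Gaussian multiplicative chaos.
\end{abstract}

\section{Introduction}

Quantum Loewner evolution was introduced by Miller and Sheffield \cite{MS16} as a candidate scaling limit for the Eden model, diffusion limited aggregation and related growth models on random planar maps. The process $\QLE(\gamma^2,\eta)$ is an increasing family of hulls in a $\gamma$-Liouville quantum gravity (LQG) surface, and $\eta$ measures how the growth rate depends on harmonic measure. For parameters on two curves in the $(\gamma^2,\eta)$-plane it is constructed as follows. One runs a radial SLE for $\delta$ units of capacity time, moves the tip to a freshly sampled boundary point, and repeats. QLE is any subsequential limit as $\delta\to0$.

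This definition does not say whether the limit is unique, or whether the randomness used to resample the tip survives in it. Both questions are raised in \cite{MS16}. The limit solves a Loewner equation, but the driving measure is a multiplicative chaos of the field on the moving boundary. It depends on the solution only measurably, so the usual uniqueness theory for differential equations does not apply.

The case $(\gamma^2,\eta)=(8/3,0)$ corresponds to the Eden model on uniform maps. For this case Miller and Sheffield later built a second process, in which the steps are measured in quantum natural time. They used it to define the $\sqrt{8/3}$-LQG metric and to identify that metric with the Brownian map \cite{MS20,MS21}. Ang and Mithal \cite{AM26} have constructed natural time versions for other parameters. The steps of these processes are intrinsic to the explored surface. Capacity steps are not, since their size and position depend on the conformal structure of the unexplored region. To our knowledge it has remained open whether the two versions of $\QLE(8/3,0)$ agree, and the original QLE has not been shown to be unique for any parameter. We settle the case $(8/3,0)$.

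\begin{theorem}\label{thm-main}
As $\delta\to0$, the capacity time approximations to $\QLE(8/3,0)$ converge in probability. The limit is a measurable function of the field: its hull at time $t$ is the filled neighborhood of the boundary, in the $\sqrt{8/3}$-LQG metric, which has capacity $t$. Moreover, this is the only solution of the $\QLE(8/3,0)$ equation in the sense of Definition~\ref{def-qle}.
\end{theorem}

The last assertion does not assume that the solution is Markovian or that it comes from an approximation scheme. Along the way we prove that filled metric balls do solve the equation (Theorem~\ref{thm-loewner}). This is the form of the driving measure predicted in \cite{MS16}. It is also the starting point of the stochastic PDE for metric growth studied by Dub\'edat and Falconet \cite{DF23}.

Our strategy comes from the proof by Ang and Yu \cite{AY23} that whole-plane $\SLE_\kappa$ is reversible for $\kappa>8$. They also had to reconcile capacity time with an intrinsic clock. They did so by stopping a radial exploration at a Lebesgue-typical time, when the unexplored surface is an explicit Liouville field. They moved between the fields with bulk insertions $Q+\frac\gamma4$ and $Q-\frac\gamma4$ by Girsanov's theorem, and concluded from a symmetry exchanging the two ends of the exploration. The same two fields appear here at $\gamma=\sqrt{8/3}$. The first is the stationary law of QLE, and the second is what metric growth leaves unexplored. We use this scheme, but none of the theorems of \cite{AY23}.

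To prove Theorem~\ref{thm-main}, we show that the distance from a typical point $z$ to the QLE hull decreases at a rate which does not depend on $z$. We cannot differentiate this distance using the Loewner equation. We therefore grow a metric ball from $z$, and follow the radius at which the annulus between the ball and the hull has a given small modulus. This radius moves at a speed given by the ratio of two chaos measures, one on each side of the annulus. At a Lebesgue-typical radius the annulus carries a Liouville field, by a theorem of Ang, Remy and Sun \cite{ARS25}, and the symmetric roles of its two sides give an $L^2$ bound on the ratio. A suitable average of the ratio over small moduli then converges strongly to $1$. This last statement concerns only the law of the field at one time, so it applies to every solution.

Growing from two ends is also central to the proof in \cite{MS20} that the natural time distance is symmetric. Approximating a conserved quantity by differentiable ones is in the spirit of DiPerna and Lions \cite{DL89}.

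\medskip\noindent\textbf{Outline.}
Section~\ref{sec-prelim} collects the background and defines QLE. In Section~\ref{sec-loewner} we derive the Loewner equation for metric balls. In Section~\ref{sec-two} we study growth from two ends and prove Theorem~\ref{thm-main}. Section~\ref{sec-open} lists some questions.

\section{Preliminaries}\label{sec-prelim}

We use the language of probability for $\sigma$-finite measures, and write $M[F]$ for $\int F\,dM$ and $|M|$ for the total mass of $M$. Constants $c,C\in(0,\infty)$ may change from line to line. Throughout,
\[
\gamma=\sqrt{8/3},\qquad \xi=\frac\gamma4=\frac1{\sqrt6},\qquad Q=\frac2\gamma+\frac\gamma2=5\xi .
\]
Thus $\gamma=Q-\xi$ and
\begin{equation}\label{eq-exponent}
\xi Q+\xi^2=1.
\end{equation}

\subsection{The Gaussian free field and Liouville quantum gravity}

Let $P$ be the law of the free boundary Gaussian free field (GFF) $h$ on the unit disk $\D$, with covariance
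$G(z,w)=-\log|z-w|-\log|1-z\bar w|$. We write $\E$ for expectation under $P$. For a conformal map $g$, set $g\bullet\phi=\phi\circ g^{-1}+Q\log|(g^{-1})'|$. Fix a smooth probability density $\theta$ with compact support in $\D\setminus\{0\}$. We will use $(\phi,\theta)$ to keep track of additive constants.

For a variant $\phi$ of the GFF, let $\cA_\phi$ be its quantum area measure and $\ell_\phi$ the quantum length of $\partial\D$. With $\phi_\eps$ the semicircle average, define the boundary measures
\[
\nu_\phi(dx)=\lim_{\eps\to0}\eps^{\xi^2}e^{-\xi\phi_\eps(x)}\,dx,\qquad \bar\nu_\phi=\nu_\phi/|\nu_\phi| .
\]
Adding a constant $c$ to $\phi$ multiplies $\nu_\phi$ by $e^{-\xi c}$ and $\ell_\phi$ by $e^{2\xi c}$. The $\nu_h$-mass of an arc has finite moments of all orders in $(-\infty,6)$, and its quantum length has finite moments of all orders in $(-\infty,\frac32)$. See \cite{BP} for these facts and for the Girsanov formula for chaos measures. By \eqref{eq-exponent}, if $\psi$ is conformal near $\partial\D$ and preserves $\partial\D$, then a.s.
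\begin{equation}\label{eq-nu-cov}
\nu_{\psi\bullet\phi}=\psi_*\big(|\psi'|^2\nu_\phi\big).
\end{equation}

Let $D_\phi$ be the $\gamma$-LQG metric \cite{DDDF20,GM21a}. We use the following properties.
\begin{itemize}
\item[(D1)] It is a length metric, and its internal metric on an open set is determined by the field in that set. Adding a continuous function $f$ to $\phi$ multiplies the length element by $e^{\xi f}$. A deterministic conformal map $g$ a.s.\ carries $D_\phi$-lengths to $D_{g\bullet\phi}$-lengths \cite{GM21a,GM21b}.
\item[(D2)] The metric $D_h$ extends continuously to $\ol\D$, where it induces the Euclidean topology \cite{HM}.
\item[(D3)] For the field $h+\alpha G(\cdot,0)$, the origin is at finite distance from other points if $\alpha<Q$, and at infinite distance if $\alpha>Q$ \cite{DFGPS20}.
\item[(D4)] Let $B=B(w,\eps)$ with $1-|w|\ge10\eps$, and let $2B$, $4B$ be its concentric dilates. Let $d_h(B)=D_h(B,\partial(2B))$, and let $h_B$ be the average of $h$ on $\partial(4B)$. Then $Y_B:=\eps^{\xi Q}e^{\xi h_B}/d_h(B)$ has moments of every positive order, bounded uniformly in $B$. This follows from the concentration of distances between sets \cite[Proposition 3.1]{DFGPS20} and the Markov property of the GFF.
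\end{itemize}

Let $H_\phi(z)$ be the infimum of the $D_\phi$-lengths of paths from $z$ which leave every compact subset of $\D$. For $0<s<H_\phi(0)$, define
\[
N_s(\phi)=\{H_\phi\le s\},\qquad U_s(\phi)=\text{the component of }\D\setminus N_s(\phi)\text{ containing }0 .
\]
We call $\ol\D\setminus U_s(\phi)$ the \emph{filled $s$-neighborhood of the boundary}. Its \emph{capacity} $T_s(\phi)$ is minus the logarithm of the conformal radius of $U_s(\phi)$ seen from $0$.

\subsection{Loewner chains}

A \emph{chain} is a decreasing family of simply connected domains $\Omega_t\ni0$ which is continuous in the Carath\'eodory sense. Let $g_t:\Omega_t\to\D$ be conformal with $g_t(0)=0$ and $g_t'(0)>0$. If $t\mapsto\log g_t'(0)$ is absolutely continuous, there are finite \emph{driving measures} $\lambda_t$ on $\partial\D$, defined for a.e.\ $t$, such that
\begin{equation}\label{eq-loewner}
\partial_tg_t(w)=g_t(w)\int\frac{x+g_t(w)}{x-g_t(w)}\,\lambda_t(dx).
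\end{equation}
The chain is \emph{parametrized by capacity} if $\Omega_0=\D$ and $|\lambda_t|=1$. Such chains form a compact space under local uniform convergence of $(t,w)\mapsto g_t^{-1}(w)$. This convergence is equivalent to weak convergence of $\lambda_t(dx)\,dt$ on bounded time intervals \cite{MS16}. We write $\cP(w,x)=\mathrm{Re}\,\frac{x+w}{x-w}$.

The \emph{modulus} of an annulus conformally equivalent to $\{e^{-m}<|w|<1\}$ is $m$. Let $K$ be a nondegenerate continuum in a simply connected domain $\Omega$, and let $G_\Omega$ be the Dirichlet Green function, with $G_\D(0,w)=-\log|w|$. It is classical that the annulus between $K$ and $\partial\Omega$ has modulus
\begin{equation}\label{eq-energy}
m=\min_\mu\iint G_\Omega(w,w')\,\mu(dw)\mu(dw'),
\end{equation}
where $\mu$ ranges over probability measures on $K$. The minimizer is unique.

\begin{lemma}\label{lem-modulus}
Let $(\Omega_t)$ be a chain with driving measures $\lambda_t$. Let $K\subset\Omega_0$ be a nondegenerate continuum which meets $\Omega_{t_0}$. While $K\subset\Omega_t$, let $\psi_t$ map the annulus between $g_t(K)$ and $\partial\D$ onto $\{e^{-m_t}<|w|<1\}$, preserving $\partial\D$. Afterwards set $m_t=0$. If $\chi$ is smooth and vanishes near $0$, then
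\[
\chi(m_0)-\chi(m_{t_0})=\int_0^{t_0}\chi'(m_t)\int|\psi_t'|^2\,d\lambda_t\,dt .
\]
\end{lemma}
\begin{proof}
A direct computation from \eqref{eq-loewner} gives Hadamard's formula
\[
\partial_tG_{\Omega_t}(w,w')=-\int\cP(g_t(w),x)\,\cP(g_t(w'),x)\,\lambda_t(dx).
\]
Let $\mu_t$ be the minimizer in \eqref{eq-energy} for $\Omega_t$. By uniqueness, it is weakly continuous in $t$ while $K\subset\Omega_t$. Its Green potential on the annulus is $-\log|\psi_t\circ g_t|$, so $\int\cP(g_t(w),x)\mu_t(dw)=|\psi_t'(x)|$. Using $\mu_t$ as a competitor at time $t'$ and $\mu_{t'}$ as a competitor at time $t$, we find that $m_t$ is locally absolutely continuous while $K\subset\Omega_t$, with $\partial_tm_t=-\int|\psi_t'|^2d\lambda_t$.

Suppose that $K\subset\Omega_t$ first fails at a time $t_1\le t_0$. As $t\uparrow t_1$, the continuum $g_t(K)$ approaches $\partial\D$ while one of its points stays in a compact set. Its hyperbolic diameter diverges, so $m_t\to0$. The formula follows.
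\end{proof}

\subsection{Quantum Loewner evolution}

Let $\bbQ$ be the law of $h+(Q+\xi)G(\cdot,0)$ when $P$ is weighted by $|\nu_h|/\E|\nu_h|$. The construction of $\QLE(8/3,0)$ rests on the following result.

\begin{lemma}[{\cite[Theorem 5.1]{MS16}}]\label{lem-stationary}
Sample $\phi$ from $\bbQ$ and then $X$ from $\bar\nu_\phi$. Let $(g_t)$ be the radial $\SLE_6$ chain driven by a unit mass at $X_t=Xe^{i\sqrt6\beta_t}$, where $\beta$ is an independent Brownian motion. For each $t$, the pair $(g_t\bullet\phi,X_t)$ has the law of $(\phi,X)$, with fields viewed modulo additive constants.
\end{lemma}

Given $X$, the field has the law of $h+(Q+\xi)G(\cdot,0)-\xi G(\cdot,X)$. The cited theorem is stated for this field and for the reverse Loewner flow, which generates the forward SLE hull at each fixed time.

For a chain coupled with $\phi\sim\bbQ$, write $\phi_t=g_t\bullet\phi$. The \emph{$\delta$-approximation} is defined inductively. At time $k\delta$, given $\phi$ and the past, sample a point $X^k$ from $\bar\nu_{\phi_{k\delta}}$. Then drive the chain until time $(k+1)\delta$ by a unit mass at $X^ke^{i\sqrt6(\beta_t-\beta_{k\delta})}$.

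\begin{definition}\label{def-qle}
A \emph{solution of the $\QLE(8/3,0)$ equation} is a coupling of $\phi\sim\bbQ$ with a chain $(\Omega_t)_{t\ge0}$ parametrized by capacity such that the following hold.
\begin{enumerate}
\item[(i)] \emph{Locality.} For each $t$ and each open ball $V$ with $\ol V\subset\D\setminus\{0\}$, the conditional law of $\Omega_t$ given $\phi$, restricted to the event $\{\ol V\subset\Omega_t\}$, is determined by $\phi|_{\D\setminus\ol V}$.
\item[(ii)] \emph{Stationarity.} For each $t$, the field $\phi_t$ has law $\bbQ$ modulo additive constants.
\item[(iii)] \emph{Dynamics.} Almost surely, $\lambda_t=\bar\nu_{\phi_t}$ for a.e.\ $t$.
\end{enumerate}
\end{definition}

We use (i) only to change coordinates. On $\{\ol V\subset\Omega_t\}$, given $g_t$ and the field outside $\ol V$, the field in $V$ is a Dirichlet GFF plus a harmonic function. Hence for each $t$, a.s., the map $g_t$ carries $D_\phi$-lengths and $\cA_\phi$ in $\Omega_t\setminus\{0\}$ to $D_{\phi_t}$-lengths and $\cA_{\phi_t}$.

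The next lemma is essentially the existence theorem of \cite{MS16}. We include the argument for our formulation.

\begin{lemma}\label{lem-exist}
Every subsequential limit in law of the pair formed by $\phi$ and the $\delta$-approximation is a solution.
\end{lemma}
\begin{proof}
The $\delta$-approximation satisfies (ii) by Lemma~\ref{lem-stationary}. It satisfies (i) by induction on the steps, since on $\{\ol V\subset\Omega_{k\delta}\}$ the measure $\bar\nu_{\phi_{k\delta}}$ does not depend on the field in $\ol V$.

Property (ii) passes to the limit because $(\phi,g)\mapsto g\bullet\phi$ is continuous in a local Sobolev space of negative index. For (i), let $F$ be a bounded continuous function vanishing outside the open set $\{\ol V\subset\Omega_t\}$. The variables $\E[F(g_t)\mid\phi]$ converge weakly in $L^2(\bbQ)$ along the subsequence. The subspace of functions of $\phi|_{\D\setminus\ol V}$ is weakly closed, so (i) holds in the limit.

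For (iii), let $F$ be Lipschitz on $\partial\D$. The variables $F(X^k)-\bar\nu_{\phi_{k\delta}}[F]$ are bounded martingale differences, and the driving point moves by $O(\sqrt\delta)$ in $L^1$ during a step. Therefore
\[
\int_0^t\lambda_{t'}[F]\,dt'-\delta\sum_{k<t/\delta}\bar\nu_{\phi_{k\delta}}[F]\longrightarrow0\quad\text{in probability.}
\]
Approximate $\phi\mapsto\bar\nu_\phi[F]$ in $L^1(\bbQ)$ by bounded continuous functions of the field modulo constants. By (ii), the resulting error is small uniformly in $\delta$ and also in the limit. For continuous functions the Riemann sums converge, and (iii) follows.
\end{proof}

\subsection{Liouville fields cut out by metric balls}

Let $\LF$ be the law of $h+\gamma G(\cdot,0)+c$ under $P\times e^{-\xi c}\,dc$. This is the Liouville field with a bulk insertion $\gamma=Q-\xi$.

Let $\cM$ be the infinite measure on two-pointed $\gamma$-quantum spheres. With the metric $D$, these are the Brownian spheres with two uniform points \cite{MS21,GM21a}. Embed a sample as a field $\Phi$ on $\mathbb C$, with marked points $\infty$ and $0$ and a uniformly random rotation. Put $R=D_\Phi(\infty,0)$. For $0<r<R$, let $\cU_r$ be the component of $\{D_\Phi(\infty,\cdot)>r\}$ containing $0$. Let $g_r$ be its uniformizing map, and set $\Phi_r=g_r\bullet\Phi$ and $T(r)=\log g_r'(0)$.

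In a length space, every point at distance $r>0$ from $\infty$ is a limit of points at smaller distance. It follows that $(\cU_r)$ is a chain. The function $T$ is strictly increasing, and
\begin{equation}\label{eq-flow}
U_s(\Phi_r)=g_r(\cU_{r+s}),\qquad T_s(\Phi_r)=T(r+s)-T(r),\qquad H_{\Phi_r}(0)=R-r .
\end{equation}
The following two descriptions of what remains at a Lebesgue-typical radius combine known results.

\begin{proposition}\label{prop-disk}
Under $\cM\times 1_{0<r<R}\,dr$, the law of $\Phi_r$ is a constant multiple of $\LF$.
\end{proposition}
\begin{proof}
By \cite{MS20,MS21}, the unexplored surface is, given its boundary length, a quantum disk with one bulk marked point. The time reversal of the boundary length process is an excursion of the $\frac32$-stable continuous state branching process, whose occupation measure is $C\ell^{-3/2}d\ell$. Under $\LF$ the boundary length also has law $C\ell^{-3/2}d\ell$, and $\LF$ describes the quantum disk with one bulk marked point by \cite[Theorem 3.4]{ARS23}.
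\end{proof}

Let $\cC_m=[0,m]\times(\R/2\pi\mathbb Z)$. Let $\LF_m$ be the law of a free boundary GFF on $\cC_m$ plus a constant sampled from Lebesgue measure.

\begin{proposition}\label{prop-annulus}
Sample $(\phi,r)$ from $\LF\times1_{0<r<H_\phi(0)}\,dr$. Consider the annulus between $\partial\D$ and the closed $D_\phi$-ball of radius $r$ about $0$. As a quantum surface, it has law $\int_0^\infty\varrho(m)\,\LF_m\,dm$ for a deterministic function $\varrho\ge0$.
\end{proposition}
\begin{proof}
Given $r$ and its outer and inner boundary lengths $\ell,\ell'$, this surface is the Brownian annulus with those lengths \cite{ARS25,LM}. By \cite{LM}, given $\ell$ and $r$, the sub-probability density of $\ell'$ is
\[
Cr^{-3}\frac{\ell}{\ell+\ell'}\sqrt{\ell'}\,e^{-c\ell'/r^2}.
\]
Integrating in $r$ and multiplying by $\ell^{-3/2}$ shows that $(\ell,\ell')$ has density $C(\ell\ell')^{-1/2}(\ell+\ell')^{-1}$. The mixture of Brownian annuli with this density has the stated form by \cite[Theorem 1.3]{ARS25}. There $\varrho$ is expressed through the Dedekind eta function; we will not need the formula.
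\end{proof}

\section{The Loewner equation for metric balls}\label{sec-loewner}

This section is devoted to the following result.

\begin{theorem}\label{thm-loewner}
There is a constant $\fc\in(0,\infty)$ such that, $\cM$-almost everywhere, the chain $(\cU_r)_{0<r<R}$ solves \eqref{eq-loewner} with driving measures $\lambda_r=\fc\,\nu_{\Phi_r}$. Moreover, for $\LF$-a.e.\ $\phi$,
\begin{equation}\label{eq-rate}
\lim_{s\to0}T_s(\phi)/s=\fc\,|\nu_\phi| .
\end{equation}
\end{theorem}

In Section~\ref{sec-ac} we show that capacity is absolutely continuous in the radius, so that driving measures exist. In Section~\ref{sec-identify} we identify them from the way they respond to a shift of the field. This is the principle behind Shamov's characterization of multiplicative chaos \cite{Sha16}.

\subsection{Absolute continuity of the capacity}\label{sec-ac}

For $n\ge1$, cover $\{2^{-n-1}\le1-|w|\le2^{-n}\}$ by a family $\mathcal B_n$ of $O(2^n)$ balls of radius $2^{-n}/100$. We take them centered in this set and with bounded overlap. Let
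\[
W_n(\phi)=4^{-n}\sum_{B\in\mathcal B_n}\frac1{d_\phi(B)} .
\]

\begin{lemma}\label{lem-W}
We have $\sup_n\E[W_n(h)^2]<\infty$. Moreover, if $N_{s_0}(\phi)\subset\{|w|>\frac12\}$ and $2^{-n}<s_0$, then
\begin{equation}\label{eq-log-average}
\frac1n\int_{2^{-n}}^{s_0}\frac{T_s(\phi)}{s}\,\frac{ds}s\le\frac Cn\Big(1+\sum_{j\le n}W_j(\phi)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $B,B'\in\mathcal B_n$ have centers $w,w'$. From the formula for $G$,
\[
\E\big[e^{-\xi(h_B+h_{B'})}\big]\le C\,4^{n\xi^2}\big(|w-w'|+2^{-n}\big)^{-2\xi^2}.
\]
Weighting by this exponential shifts $h$ by a function whose oscillations on $4B$ and on $4B'$ are bounded by a constant. By (D1) and (D4), the weighted mean of $Y_BY_{B'}$ is bounded. Using \eqref{eq-exponent} and $2\xi^2=\frac13$, we get
\[
\E[W_n(h)^2]\le C\,4^{-n}\sum_{B,B'\in\mathcal B_n}\big(|w-w'|+2^{-n}\big)^{-1/3}\le C .
\]

Let $Z$ be a planar Brownian motion from $0$, and let $\tau$ be its hitting time of $N_s(\phi)$. Then $T_s(\phi)=E[-\log|Z_\tau|]$, where $E$ averages over $Z$ only. A ball $B\in\mathcal B_j$ is hit before $\partial\D$ with probability $O(2^{-j})$, and $-\log|w|=O(2^{-j})$ on $B$. If $B$ meets $N_s(\phi)$, then $d_\phi(B)\le s$. So for $s\le s_0$,
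\[
T_s(\phi)\le C\sum_{j\ge1}4^{-j}\sum_{B\in\mathcal B_j}1_{d_\phi(B)\le s}.
\]
Now $\int_{2^{-n}}^\infty1_{d\le s}\,s^{-2}ds=\min(1/d,2^n)$. Using the bound $1/d$ for $j\le n$ and the bound $2^n$ for $j>n$ gives \eqref{eq-log-average}.
\end{proof}

With $Z$ and $\tau$ as above, define a measure of total mass $T_s(\phi)$ on $\partial\D$ by
\[
\mu_s^\phi(dx)=E\big[-\log|Z_\tau|\,;\ Z_\tau/|Z_\tau|\in dx\big].
\]

\begin{lemma}\label{lem-ac}
For $\LF$-a.e.\ $\phi$, the weak limit $\lambda(\phi)=\lim_{s\to0}s^{-1}\mu_s^\phi$ exists, and $|\lambda(h+\gamma G(\cdot,0))|\in L^2(P)$. Moreover, $\cM$-almost everywhere, $T$ is locally absolutely continuous and $(\cU_r)$ has driving measures $\lambda(\Phi_r)$.
\end{lemma}
\begin{proof}
Let $\ol W_n=\frac1n\sum_{j\le n}W_j$. By Proposition~\ref{prop-disk} and Lemma~\ref{lem-W}, for each $M>0$,
\[
\sup_n\ \cM\Big[\int_0^R\ol W_n(\Phi_r)^2\,1_{|(\Phi_r,\theta)|\le M}\,dr\Big]<\infty .
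\]
The function $r\mapsto(\Phi_r,\theta)$ is continuous. By Fatou's lemma, almost everywhere we have $\liminf_n\int_I\ol W_n(\Phi_r)^2dr<\infty$ for every compact interval $I\subset(0,R)$.

A single $s_0$ satisfies the hypothesis of \eqref{eq-log-average} for all $\Phi_r$ with $r\in I$. By \eqref{eq-flow}, the left side of \eqref{eq-log-average} at $\Phi_r$, multiplied by $dr$, converges weakly on $I$ to $(\log2)\,dT$. It is bounded in $L^2(I)$ along a subsequence. Hence $dT$ has a density, and driving measures $\lambda_r$ exist.

For fixed $w$ and small $s$,
\[
G_\D(0,w)-G_{U_s(\phi)}(0,w)=E[G_\D(Z_\tau,w)]=(1+o(1))\int\cP(w,x)\,\mu_s^\phi(dx),
\]
because $N_s(\phi)$ shrinks to $\partial\D$. Take $\phi=\Phi_r$. By \eqref{eq-loewner} and Lebesgue differentiation, for a.e.\ $r$ the left side is $s\int\cP(w,x)\lambda_r(dx)+o(s)$ for all $w$. Poisson integrals determine measures, so $s^{-1}\mu_s^{\Phi_r}\to\lambda_r$. By Proposition~\ref{prop-disk}, $\lambda(\phi)$ exists for $\LF$-a.e.\ $\phi$.

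Adding a constant to the field only rescales $s$, so the limit also exists $P$-a.s.\ for $h+\gamma G(\cdot,0)$. The $L^2$ bound follows from \eqref{eq-log-average} and Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-loewner}}\label{sec-identify}

\begin{lemma}\label{lem-weyl}
If $f$ is smooth on $\ol\D$, then $\lambda(\phi+f)=e^{-\xi f}\lambda(\phi)$ for $\LF$-a.e.\ $\phi$.
\end{lemma}
\begin{proof}
Both measures exist almost everywhere by the Cameron--Martin theorem. Let $J$ be a closed arc contained in the interior of a closed arc $J'$. Let $S=\{w:w/|w|\in J\}$, and take $p>\max_Je^{-\xi f}$. By (D2), a short path from $S$ to $\partial\D$ stays close to $J$. So (D1) gives
\begin{equation}\label{eq-inclusion}
N_s(\phi+f)\cap S\subset N_{ps}(\phi)\cap S\qquad\text{for small }s.
\end{equation}

For a relatively closed set $A\subset\D\setminus\{0\}$, let $\mathrm{cap}(A)$ be the mean of $-\log|Z|$ at the hitting time of $A\cup\partial\D$. It is increasing in $A$, since $-\log|\cdot|$ is positive and superharmonic. We claim that
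\[
\mu_s^{\phi+f}(J)\le\mathrm{cap}\big(N_s(\phi+f)\cap S\big)\le\mathrm{cap}\big(N_{ps}(\phi)\cap S\big)\le\mu^\phi_{ps}(J')+o\big(T_{ps}(\phi)\big).
\]
The first inequality holds by definition, and the second by \eqref{eq-inclusion}. For the third, stop $Z$ at its first visit $y$ to $N_{ps}(\phi)$. If $y/|y|\in J'$, the conditional contribution is at most $-\log|y|$. Otherwise $Z$ goes on to reach $S$ before $\partial\D$ with probability at most $C(1-|y|)$. It then collects at most $\sup_{N_{ps}(\phi)}(-\log|\cdot|)=o(1)$. This proves the claim.

Divide by $s$, let $s\to0$, and let $J'$ decrease to $J$. We find that the $\lambda(\phi+f)$-mass of the interior of $J$ is at most $\lambda(\phi)(J)\max_Je^{-\xi f}$. Partitioning the circle into short arcs whose endpoints are not atoms gives $\lambda(\phi+f)\le e^{-\xi f}\lambda(\phi)$. Exchanging the two fields gives the reverse inequality.
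\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-loewner}]
Let $\phi=h+\gamma G(\cdot,0)$. By rotation invariance and Lemma~\ref{lem-ac}, we have $\E\lambda(\phi)=\fc\,\E\nu_\phi$ for some $\fc\in[0,\infty)$. Let $\rho\in C_c^\infty(\D)$ and $f=\int G(\cdot,w)\rho(w)\,dw$, and let $F$ be continuous on $\partial\D$. Girsanov's theorem and Lemma~\ref{lem-weyl} give
\[
\E\Big[e^{(h,\rho)}\big(\lambda(\phi)[F]-\fc\,\nu_\phi[F]\big)\Big]
=\E\big[e^{(h,\rho)}\big]\,\E\Big[\lambda(\phi)[e^{-\xi f}F]-\fc\,\nu_\phi[e^{-\xi f}F]\Big]=0 .
\]
The variables $e^{(h,\rho)}$ span a dense subspace of $L^2(P)$, so $\lambda(\phi)=\fc\,\nu_\phi$. Both sides scale in the same way when a constant is added, so the identity holds $\LF$-almost everywhere. Finally, $\fc>0$ because $T$ is absolutely continuous and strictly increasing. The theorem now follows from Lemma~\ref{lem-ac}.
\end{proof}

\section{Growth from two ends}\label{sec-two}

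We now prove Theorem~\ref{thm-main}. The main step is to approximate the distance to the boundary by functionals which can be differentiated along any chain.

Fix a field $\phi$ and a point $z$. For $r<H_\phi(z)$, consider the annulus between $\partial\D$ and the closed $D_\phi$-ball of radius $r$ about $z$. Let $\psi_r$ map it onto $\{e^{-m(r)}<|w|<1\}$, preserving $\partial\D$, and set
\[
a(r)=\int|\psi_r'|^2\,d\nu_\phi .
\]
A \emph{cutoff} is a smooth nondecreasing function $\chi:[0,\infty)\to[0,1]$ which vanishes near $0$ and equals $1$ on $[\frac1{100},\infty)$. Define
\[
f_\chi(\phi,z)=\int_0^{H_\phi(z)}\chi(m(r))\,dr,\qquad
u_\chi(\phi,z)=\fc\int_0^{H_\phi(z)}\chi'(m(r))\,a(r)\,dr .
\]
Both are linear in $\chi$. If $\chi_n\to1$ pointwise on $(0,\infty)$, then $f_{\chi_n}(\phi,z)\to H_\phi(z)$. By (D1) and \eqref{eq-nu-cov}, the quantity $u_\chi$ is unchanged by adding a constant to $\phi$, and by a M\"obius change of coordinates.

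The function $u_\chi$ is the speed at which $f_\chi$ decreases. More precisely, suppose a chain has driving measures $\fc\,\dot s(t)\,\nu_{\phi_t}$, where $\phi_t=g_t\bullet\phi$. Suppose also that $g_t$ preserves LQG lengths for $t=t_0$ and for a.e.\ $t\le t_0$. Let $z\in\Omega_{t_0}$. Applying Lemma~\ref{lem-modulus} to each ball about $z$ and integrating over the radius gives
\begin{equation}\label{eq-transport}
f_\chi(\phi,z)-f_\chi(\phi_{t_0},g_{t_0}(z))=\int_0^{t_0}u_\chi(\phi_t,g_t(z))\,\dot s(t)\,dt .
\end{equation}

\begin{proposition}\label{prop-speed}
There are cutoffs $\chi_n$, converging to $1$ pointwise on $(0,\infty)$, such that
\[
u_{\chi_n}(h+\gamma G(\cdot,0),0)\longrightarrow1\qquad\text{in }L^{3/2}(P).
\]
\end{proposition}

In Section~\ref{sec-thin} we bound $u_\chi$ in $L^2$, uniformly in $\chi$. In Section~\ref{sec-proofs} we deduce Proposition~\ref{prop-speed} and then Theorem~\ref{thm-main}.

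\subsection{Comparing the two sides of a thin annulus}\label{sec-thin}

For a field on $\cC_m$, call the two boundary circles outer and inner. Let $a$ and $b$ be their respective $\nu$-masses, and let $\ell$ be the quantum length of the outer circle. Write $\E_m$ for expectation with respect to the free boundary GFF on $\cC_m$. The quantities in the next lemma are unchanged by adding a constant to the field, so no normalization is needed.

\begin{lemma}\label{lem-thin}
There is $C<\infty$ such that $\E_m[\sqrt\ell\,a^2/b]\le C\,\E_m[\sqrt\ell\,b]$ for all $m\le\frac1{100}$.
\end{lemma}
\begin{proof}
Rescaling the cylinder multiplies both sides by the same factor, so we take it to have width $1$ and circumference $2\pi/m$. All constants below are independent of $m$. Cut the cylinder into rectangles $S_j$ of lengths in $[1,2]$. Let $a_j$ and $b_j$ be the $\nu$-masses of the outer and inner sides of $S_j$. By Cauchy--Schwarz, $a^2/b\le\sum_ja_j^2/b_j$. It therefore suffices to prove
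\begin{equation}\label{eq-local}
\E_m[\sqrt\ell\,a_j^2/b_j]\le C\,\E_m[\sqrt\ell\,b_j].
\end{equation}
Let $S^+$ be $S_j$ lengthened by $2$ at each end. Write $\ell=\ell_1+\ell_2$, where $\ell_1$ is the contribution of $S^+$. It is enough to prove \eqref{eq-local} with $\ell$ replaced by $\ell_1$, and with $\ell$ replaced by $\ell_2$.

For $\ell_1$, normalize the field to have mean zero on $S^+$. Its covariance along the boundary of the cylinder in $S^+$ is then $-2\log|x-y|+O(1)$, so the moments of $\ell_1,a_j,b_j$ are bounded uniformly in their ranges of finiteness. H\"older's inequality with exponents $(2,\frac52,10)$ gives
\[
\E_m[\sqrt{\ell_1}\,a_j^2/b_j]\le\E_m[\ell_1]^{1/2}\,\E_m[a_j^5]^{2/5}\,\E_m[b_j^{-10}]^{1/10}\le C .
\]
Jensen's inequality and the negative moments give $\E_m[\sqrt{\ell_1}\,b_j]\ge c$.

For $\ell_2$, use the Markov property to write the field in $S^+$ as $\fh+h^0$. Here $\fh$ is harmonic with Neumann conditions on the long sides of $S^+$, and $h^0$ is a GFF which is free on the long sides and zero on the short sides. The field $h^0$ is independent of $(\fh,\ell_2)$. Let $x_0$ be the center of $S_j$, and put
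\[
\Psi=\sqrt{\ell_2}\,e^{-\xi\fh(x_0)},\qquad \Delta_x=\fh(x)-\fh(x_0).
\]
We claim that for each fixed $p\in\R$, uniformly over $x$ within distance $1$ of $S_j$,
\begin{equation}\label{eq-tilt}
c\,\E_m[\Psi]\le\E_m[\Psi e^{p\Delta_x}]\le C\,\E_m[\Psi].
\end{equation}

Indeed, $\Delta_x$ is the integral of the field against a signed measure of total mass zero, with bounded density on the short sides of $S^+$. Its variance is bounded. Its covariance with the field is a function of bounded oscillation on the whole cylinder. To see this, split the field into its averages across the width and the remainder. The averages form a Brownian bridge around the cylinder, whose contribution has slope $O(1)$ in $S^+$ and $O(m)$ elsewhere. The remainder has exponentially decaying covariance, with an integrable singularity on the diagonal. A shift of bounded oscillation changes $\Psi$ by a bounded factor, since $\Psi$ is unchanged by constant shifts. So \eqref{eq-tilt} follows from Girsanov's theorem.

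Let $O=\sup_{S_j}|\Delta_x|$, and let $\sigma$ be the uniform probability measure on $S_j$ lengthened by $1$ at each end. Reflection and the mean value property give $O\le C\int|\Delta_x|\,\sigma(dx)$. By Jensen's inequality,
\[
e^{3\xi O}\le\int\big(e^{C\Delta_x}+e^{-C\Delta_x}\big)\,\sigma(dx).
\]
Averaging over $h^0$ first and then using \eqref{eq-tilt}, we obtain
\[
\E_m[\sqrt{\ell_2}\,a_j^2/b_j]\le C\,\E_m[\Psi e^{3\xi O}]\le C\,\E_m[\Psi].
\]
In the same way, with the integral taken over the inner side of $S_j$,
\[
\E_m[\sqrt{\ell_2}\,b_j]\ge c\int\E_m[\Psi e^{-\xi\Delta_x}]\,dx\ge c\,\E_m[\Psi].
\]
This proves \eqref{eq-local}.
\end{proof}

\begin{lemma}\label{lem-L2}
We have $\sup_\chi\E\big[\sqrt{\ell_h}\;u_\chi(h+\gamma G(\cdot,0),0)^2\big]<\infty$, the supremum being over all cutoffs.
\end{lemma}
\begin{proof}
Sample $(\phi,r)$ as in Proposition~\ref{prop-annulus}, and embed the annulus in $\cC_{m(r)}$. By \eqref{eq-nu-cov}, $a(r)$ is the $\nu$-mass of the outer circle. Here \eqref{eq-nu-cov} applies because $\psi_r$ is determined by the field away from $\partial\D$. Let $b(r)$ be the $\nu$-mass of the inner circle.

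We first show that
\begin{equation}\label{eq-inner}
-m'(r)\ge\fc\,b(r)\qquad\text{for a.e. }(\phi,r).
\end{equation}
Embed the annulus as $\{e^{-m(r)}<|w|<1\}$ with its two sides exchanged, so that the boundary of the ball becomes $\partial\D$. By Proposition~\ref{prop-annulus}, the law of the field near $\partial\D$ is absolutely continuous with respect to its law under $\LF$. The statement \eqref{eq-rate} concerns only the field near $\partial\D$. So the filled $s$-neighborhood of $\partial\D$ in this embedding has capacity $T_s=\fc\,b(r)s+o(s)$.

Removing this neighborhood leaves an annulus whose modulus is at least $m(r+s)$. Bound that modulus from above by \eqref{eq-energy}, using the uniform measure on $\{|w|=e^{-m(r)}\}$. By the mean value property, the energy of this measure is $m(r)-T_s$. This proves \eqref{eq-inner}.

Since $m(\cdot)$ is monotone, \eqref{eq-inner} gives
\begin{equation}\label{eq-b}
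\fc\int\chi'(m(r))\,b(r)\,dr\le1 .
\end{equation}
By Cauchy--Schwarz, it follows that
\begin{equation}\label{eq-cs}
u_\chi(\phi,0)^2\le\fc\int\chi'(m(r))\,\frac{a(r)^2}{b(r)}\,dr .
\end{equation}

Let $A=\{1\le\ell_\phi\le2\}$, so that $\LF[A]<\infty$. Let $\Xi$ denote either $b$ or $a^2/b$. Adding a constant $c$ to the field multiplies $\Xi$ by $e^{-\xi c}$, and
\begin{equation}\label{eq-zero-mode}
\int_\R e^{-\xi c}\,1_{1\le e^{2\xi c}\ell\le2}\,dc=C_0\sqrt\ell
\end{equation}
for a constant $C_0$. Proposition~\ref{prop-annulus} therefore gives
\[
\LF\Big[1_A\int\chi'(m(r))\,\Xi(r)\,dr\Big]=C_0\int\varrho(m)\,\chi'(m)\,\E_m[\sqrt\ell\,\Xi]\,dm .
\]
Combining this with \eqref{eq-cs}, Lemma~\ref{lem-thin} and \eqref{eq-b}, in that order, yields $\LF[1_A\,u_\chi(\phi,0)^2]\le C\,\LF[A]$. By \eqref{eq-zero-mode}, the left side is $C_0$ times the expectation in the statement.
\end{proof}

\subsection{Proofs of Proposition~\ref{prop-speed} and Theorem~\ref{thm-main}}\label{sec-proofs}

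\begin{proof}[Proof of Proposition~\ref{prop-speed}]
Take cutoffs $\widetilde\chi_n$ equal to $1$ on $[1/n,\infty)$. By Lemma~\ref{lem-L2}, the functions $u_{\widetilde\chi_n}(\cdot,0)$ have a weak subsequential limit $u$ in $L^2(\sqrt{\ell_h}\,dP)$. By Mazur's lemma, there are finite convex combinations $\chi_n$ of $\{\widetilde\chi_k:k\ge n\}$ such that $u_{\chi_n}(\cdot,0)\to u$ in norm. These are cutoffs, and they converge to $1$ pointwise on $(0,\infty)$. H\"older's inequality gives
\[
\E|v|^{3/2}\le\E[\sqrt{\ell_h}\,v^2]^{3/4}\,\E[\ell_h^{-3/2}]^{1/4},
\]
so the convergence also holds in $L^{3/2}(P)$.

It remains to show that $u=1$, which we do by testing against metric growth. View $u$ as a function of the field modulo constants. By Proposition~\ref{prop-disk} and H\"older's inequality, for each $M>0$,
\[
\cM\Big[\int_0^R|u_{\chi_n}(\Phi_r,0)-u(\Phi_r)|\,1_{|(\Phi_r,\theta)|\le M}\,dr\Big]\longrightarrow0 .
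\]
By Theorem~\ref{thm-loewner}, we may apply \eqref{eq-transport} to $(\cU_r)$ with $\dot s=1$ and $z=0$. Letting $n\to\infty$ along a subsequence and using \eqref{eq-flow}, we find that, $\cM$-almost everywhere and for a.e.\ $0<r_1<r_2<R$,
\[
\int_{r_1}^{r_2}u(\Phi_r)\,dr=H_{\Phi_{r_1}}(0)-H_{\Phi_{r_2}}(0)=r_2-r_1 .
\]
So $u(\Phi_r)=1$ for a.e.\ $r$. Proposition~\ref{prop-disk} then gives $u=1$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $(\phi,(\Omega_t))$ be any solution, and fix $t_0>0$. Let $\chi_n$ be as in Proposition~\ref{prop-speed}, and write $u_n=u_{\chi_n}$. For a field $\varphi$, put $\hat\varphi=\varphi-(\varphi,\theta)$. Define
\[
s(t)=\int_0^t\frac{dt'}{\fc\,|\nu_{\phi_{t'}}|}.
\]
This is a.s.\ finite, because $t\mapsto(\phi_t,\theta)$ is continuous and $|\nu_{\hat\phi_t}|^{-1}$ has a finite mean which does not depend on $t$. By (iii), the driving measures are $\fc\,\dot s(t)\,\nu_{\phi_t}$. So \eqref{eq-transport} holds for every $z\in\Omega_{t_0}\setminus\{0\}$.

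\medskip\noindent\textbf{Step 1: Moving the insertion.}
For $\eps>0$, let $E_\eps$ be the set of pairs $(\varphi,z)$ such that $\eps<|z|\le1-\eps$ and $D_\varphi(z,\partial B(0,\eps))>H_\varphi(z)$. We claim that
\begin{equation}\label{eq-one-time}
\bbQ\Big[\frac1{|\nu_{\hat\varphi}|}\int1_{E_\eps}(\varphi,z)\,|u_n(\varphi,z)-1|\,\cA_{\hat\varphi}(dz)\Big]\longrightarrow0 .
\end{equation}
The weight $|\nu_h|$ in the definition of $\bbQ$ cancels the denominator, up to a factor $e^{-\xi(\varphi,\theta)}$. By Girsanov's theorem, the left side is at most
\[
C_\eps\int_{\eps<|z|\le1-\eps}\E\Big[\big(1_{E_\eps}|u_n-1|\big)\big(h+\gamma G(\cdot,z)+k,\,z\big)\Big]\,dz,
\]
where $k=(Q+\xi)G(\cdot,0)-(\gamma+\xi)\int G(\cdot,w)\theta(w)\,dw$.

By (D1), the function $1_{E_\eps}|u_n-1|$ does not depend on the field in $B(0,\eps/2)$. We may therefore change $k$ in that ball to make it smooth on $\ol\D$, and then drop the indicator. Apply a M\"obius map sending $z$ to $0$. Modulo constants, the new field has the law of $h+\gamma G(\cdot,0)+k_z$, where the Dirichlet energy of $k_z$ is bounded uniformly over $|z|\le1-\eps$. By the Cameron--Martin theorem and H\"older's inequality, the expectation is at most
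\[
C_\eps\,\|u_n(h+\gamma G(\cdot,0),0)-1\|_{L^{3/2}(P)} .
\]
So \eqref{eq-one-time} follows from Proposition~\ref{prop-speed}.

\medskip\noindent\textbf{Step 2: All distances decrease at the same rate.}
Pass to a subsequence along which the left side of \eqref{eq-one-time} is summable for every $\eps\in\{1/j:j\ge3\}$. We now use (ii), the fact that $g_t$ carries $\cA_\phi$ to $\cA_{\phi_t}$, and the boundedness of $(\phi_t,\theta)$ on $[0,t_0]$. Together with Fubini's theorem, these show that a.s., for $\cA_\phi$-a.e.\ $z\in\Omega_{t_0}\setminus\{0\}$ and every such $\eps$,
\begin{equation}\label{eq-path}
\int_0^{t_0}\big(1_{E_\eps}|u_n-1|\big)(\phi_t,g_t(z))\,\dot s(t)\,dt\longrightarrow0 .
\end{equation}

Fix such a point $z$. Since $Q+\xi>Q$, property (D3) lets us choose $\eps$ with
\[
\eps<|z|,\qquad |g_{t_0}(z)|\le1-\eps,\qquad D_\phi(z,\partial B(0,\eps))>H_\phi(z).
\]
By the Schwarz lemma, $|g_t(z)|$ increases with $t$ and $g_t^{-1}(B(0,\eps))\subset B(0,\eps)$. Also $H_{\phi_t}(g_t(z))\le H_\phi(z)$. So the indicator in \eqref{eq-path} equals $1$ for a.e.\ $t\le t_0$.

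Letting $n\to\infty$ in \eqref{eq-transport} now gives
\begin{equation}\label{eq-final}
H_\phi(z)-D_\phi(z,\partial\Omega_{t_0})=s(t_0).
\end{equation}
The measure $\cA_\phi$ has full support and the left side is continuous in $z$. Hence \eqref{eq-final} holds for all $z\in\Omega_{t_0}\setminus\{0\}$.

\medskip\noindent\textbf{Conclusion.}
By \eqref{eq-final}, we have $H_\phi>s(t_0)$ on $\Omega_{t_0}$ and $H_\phi=s(t_0)$ on $\partial\Omega_{t_0}$. Therefore $\Omega_{t_0}=U_{s(t_0)}(\phi)$. Since $s\mapsto T_s(\phi)$ is strictly increasing, $s(t_0)$ is the unique $s$ with $T_s(\phi)=t_0$. This holds a.s.\ for all rational $t_0$, and by continuity for all $t_0$. So every solution is the same measurable function of $\phi$.

By compactness the $\delta$-approximations have subsequential limits, and by Lemma~\ref{lem-exist} all of them are solutions. Thus a solution exists, and the pair formed by $\phi$ and the $\delta$-approximation converges in law to it. The first coordinate is fixed and the limit of the second is a function of the first, so the convergence holds in probability.
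\end{proof}

\section{Open problems}\label{sec-open}

Our argument needs a family of quantities whose evolution under QLE can be guessed in advance, and for $(\gamma^2,\eta)=(8/3,0)$ the metric supplies one. We know of no such family for the other parameters of \cite{MS16}, and Theorem~\ref{thm-main} says nothing about them.

\begin{prob}
Is $\QLE(\gamma^2,\eta)$ determined by the field for any other pair on the two curves of \cite{MS16}? Does it agree with the natural time process of \cite{AM26}?
\end{prob}

The proof of Lemma~\ref{lem-weyl} uses only general properties of the LQG metric. In contrast, Proposition~\ref{prop-disk} and the identity \eqref{eq-exponent} are special to $\gamma=\sqrt{8/3}$.

\begin{prob}
For general $\gamma\in(0,2)$, is the capacity of a filled LQG metric ball absolutely continuous in its radius? If so, describe the driving measure.
\end{prob}

The constant $\fc$ in Theorem~\ref{thm-loewner} depends on the normalization of the metric.

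\begin{prob}
Compute $\fc$ for the metric normalized to agree with that of the Brownian map.
\end{prob}

\end{document}
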